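# The Airy line ensemble at the arctic curve of the six-vertex model in the whole disordered phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Colomo–Pronko arctic curve conjecture for the domain-wall six-vertex model for all weights with $-1<\Delta<1$. We also prove that the paths near the curve converge to the Airy line ensemble. Both statements were known when $c\ge\max(a,b)$, where the model is monotone. Outside that range monotonicity fails and paths can attract each other. We replace monotonicity by an inequality showing that contacts among the outer paths would force geometrically more contacts further inside.

## 1. Introduction

### 1.1 The result

On $\{1,\dots,N\}^2$, up-right paths enter from the left in every row and leave at the top of every column. They may touch at vertices, but may not cross or share edges. A vertex has weight $a$ if it is empty or doubly occupied, $b$ if one path goes straight, and $c$ if one path turns. In the disordered phase $\Delta=(a^2+b^2-c^2)/2ab\in(-1,1)$, and we can write
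$$a:b:c=\sin\theta:\sin(\kappa-\theta):\sin\kappa,\qquad 0<\theta<\kappa<\pi .$$
Normalize $a=1$ and put $\alpha=\pi/\kappa$.

An edge with midpoint $(p,p')$ has *time* $p+p'-\frac12$ and *height* $p-p'+\frac12$. Let $X_j(\tau)$ be the height at time $\tau$ of the path entering in row $j$, interpolated linearly. Then $X_1>X_2>\cdots$, and $X_1$ bounds the frozen south-east corner.

For $0<x<\theta$ define
$$\Phi(x)=\frac{\sin\kappa}{\sin x\,\sin(\kappa-x)},\qquad \Xi(x)=\cot x-\alpha\cot\alpha x+\cot(\theta-x)-\alpha\cot\alpha(\theta-x),$$
$$v(x)=\frac{\Phi(x)-\Phi(\theta-x)}{\Phi(x)+\Phi(\theta-x)},\qquad m(v(x))=1-v(x)-\frac{2\,\Xi(x)}{\Phi(x)+\Phi(\theta-x)} .$$
The south-east arc of the Colomo–Pronko curve is the envelope $\Gamma(s)=\inf_{|v|<1}(m(v)+vs)$. Also put
$$\xi(v)=\max_\tau\,(X_1(\tau)-v\tau)-Nm(v),\qquad \Lambda(\lambda)=\log\Big(b\cosh\lambda+\sqrt{b^2\sinh^2\lambda+c^2}\Big).$$

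**Theorem.** *Let $-1<\Delta<1$ and let $\mathcal V\subset(-1,1)$ be a compact interval. Then $m''>0$, and the following hold.*

**(i)** *There is $\delta>0$ such that, for each fixed $j$ and large $N$, with probability at least $1-e^{-N^{4/5}}$,*
$$|X_j(\tau)-N\Gamma(\tau/N)|\le N^{1-\delta}\qquad\text{for all }\tau\in-Nm'(\mathcal V).$$

**(ii)** *$\mathbb E|\xi(v)|\le CN^{1/3}$ uniformly in $v\in\mathcal V$.*

**(iii)** *Let $v=v_N\in\mathcal V$ and $\Lambda'(\lambda)=v$. Put $\tau_0=-Nm'(v)$, $q=m''(v)$, $\sigma^2=\Lambda''(\lambda)$, $\chi=(q\sigma^4/2)^{1/3}$ and $\beta=2\chi^2/\sigma^2$. Then, with $\tau=\tau_0+\beta N^{2/3}s$,*
$$\Big(\frac{X_j(\tau)-Nm(v)-v\tau}{\chi N^{1/3}}\Big)_{j\ge1}\Longrightarrow\big(\mathcal A_j(s)-s^2\big)_{j\ge1}$$
*uniformly on compact sets, where $\mathcal A$ is the Airy line ensemble.*

In particular, the frozen boundary has GUE Tracy–Widom fluctuations. Reflections of the square preserve $\Delta$, so the theorem covers all four arcs.

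### 1.2 Previous results and what is new

- At $\Delta=0$, the arctic circle is due to Jockusch–Propp–Shor [JPS] and the Airy process to Johansson [Jo].
- Colomo and Pronko [CP] conjectured the curve for $|\Delta|<1$.
- For $a=b=c$, Aggarwal [Ag] proved the curve. Fluctuation theorems are due to Ayyer–Chhita–Johansson [ACJ], Li [Li] and Liao [Lia].
- Bufetov [Bu] announced the macroscopic limit shape for $\Delta<-1$ and $-1<\Delta\le\frac12$.
- The strongest edge result is by Liao and Zhang [LZ]. They prove the arctic curve, the Airy limit and tail bounds when $c\ge\max(a,b)$, and list the rest of the disordered phase as open [LZ, §1.6].

Our theorem settles that problem. The new range $c<\max(a,b)$ contains all of $\frac12<\Delta<1$, including alternating sign matrices with weight $x^{\#\{-1\text{'s}\}}$ for $0<x<1$. Together with [LZ], it gives the Airy limit on the outer arctic arcs for every $\Delta<1$. We do not extend the sharp tail bounds of [LZ].

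### 1.3 Method and credit

Borodin and Petrov [BP, §§1.5, 8.1] compare two Yang–Baxter solvable partition functions that differ by a few extra spectral variables, and read their ratio as the mean of an observable. We do this with one extra row and one extra column. The observable is the partition function of an extra *probe* path.

For the domain-wall model, the probe, a comparison with a solvable reference weight, and the use of Rains's identity all appear in [LZ], building on the tangent method [CS]. Their estimates need $c\ge\max(a,b)$, so Section 3 gives a version valid in the whole phase.

The main new work is in Sections 4–7. When $c<a$, each contact between two paths is rewarded, and a path can be pinned to a given neighbour. However, when the weights are gauged to be stochastic, contacts inside a jointly resampled group of paths are *penalized* whenever $\Delta<1$. Lemma 4.2 converts this into a bound on contacts.

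### 1.4 Quoted results

**(IK)** [Iz] Give the vertex in row $i$ and column $j$ the weights $\sin(y_j-x_i)$, $\sin(\kappa-y_j+x_i)$, $\sin\kappa$. The domain-wall partition function is
$$\frac{\prod_{i,j}\sin(y_j-x_i)\sin(\kappa-y_j+x_i)}{\prod_{i<j}\sin(x_j-x_i)\sin(y_i-y_j)}\,\det\big[\Phi(y_j-x_i)\big].$$

**(CH)** [CH] Brownian bridges conditioned to stay ordered above a floor are stochastically increasing in their endpoints and in the floor.

**(AH)** [AH] Let $(\mathcal L_j)_{j\ge1}$ be a Brownian Gibbs line ensemble of variance 2. Suppose that for each $\epsilon>0$ there is $C$ with $\mathbb P(|\mathcal L_1(s)+s^2|\le\epsilon s^2+C)\ge1-\epsilon$ for all $s$. Then $\mathcal L$ has the law of $(\mathcal A_j(s)-s^2+\zeta's+\zeta)_j$, with $(\zeta,\zeta')$ independent of $\mathcal A$.

**(R)** Let $B$ be a two-sided Brownian motion independent of $\mathcal A$. For real $w_\pm$, the variable
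$$R=\sup_s\big(\mathcal A_1(s)-s^2+\sqrt2B(s)-4w_+s_+-4w_-s_-\big)$$
has the Baik–Rains law $H(w_+,w_-)$ [BR, CLW]. By [Ra, §4],
$$\mathbb E\,e^{2(w_++w_-)R}=e^{\frac83(w_+^3+w_-^3)},\qquad\text{and}\qquad \mathbb ER=4w_+^2\ \text{ if }w_-=-w_+ .$$

**Conventions.** Constants $C$ may change from line to line, $N$ is large, and integer parts are omitted. We write polylog for $(\log N)^C$, and call a quantity *negligible* if it is $O(N^{-n})$ for every $n$. Put $K=\log^2N$ and $\varepsilon=10^{-3}$. Unless stated otherwise, $v=\Lambda'(\lambda)$ lies in a compact subset of $(-1,1)$.

## 2. Paths and their weights

At each time step the heights are grouped into pairs $\{h,h+1\}$, the two edges entering one vertex. A path either keeps its height, with weight $c$, or moves to the other site of its pair, with weight $b$. Two paths in one pair both keep their heights. We call this a *contact*. Its weight is $1=\omega c^2$, where $\omega=c^{-2}$. Pointwise maxima and minima of paths are paths.

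Let $O_j(I)$ count the contacts of $X_j$ and $X_{j+1}$ during $I$, and let $O_{<k}=\sum_{j<k}O_j$. For $k$ strictly ordered paths, $\operatorname{wt}(X)$ is the product of their one-path weights times $\omega^{O_{<k}}$.

**Gibbs property.** Let $k\le K$ and $I=[t_1,t_2]\subset[K+1,2N-K]$. The *boundary data* are $u_i=X_i(t_1)$, $u_i'=X_i(t_2)$ for $i\le k$, and the *floor* $f=X_{k+1}$. Given everything else, the top $k$ paths on $I$ have law $Z^{-1}\operatorname{wt}(X)\,\omega^{O_k}$ on ordered configurations above $f$. This also holds for *stopping intervals*: random intervals such that the event $\{I=[t_1,t_2]\}$ does not depend on the resampled part.

**One path.** The matrix $\begin{pmatrix}be^\lambda&c\\c&be^{-\lambda}\end{pmatrix}$, indexed by edge directions, has top eigenvalue $e^{\Lambda(\lambda)}$. Let $\rho_\lambda$ be its unit Perron vector. The functions
$$\mathsf r_\lambda(\tau,h)=e^{\lambda h-\Lambda\tau}\rho_\lambda,\qquad \mathsf l_\lambda(\tau,h)=e^{-\lambda h+\Lambda\tau}\rho_\lambda$$
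are right and left harmonic for the one-path weights. The Doob transform by $\mathsf r_\lambda$ is the *$\lambda$-walk*. It has drift $v$, variance $\sigma^2$, and stationary direction law $\rho_\lambda^2$.

Let $g(v)=\inf_\lambda(\Lambda(\lambda)-\lambda v)$ and $\mathcal S(\gamma)=\int g(\gamma')$. The function $g$ is $\frac12$-Hölder on $[-1,1]$, with $g''\le-1/C$ and $g(\pm1)=\log b$. If $u'$ can be reached from $u$ in $t$ steps, the total one-path weight $G_t(u,u')$ satisfies
$$(t+1)^{-C}\le G_t(u,u')\,e^{-tg((u'-u)/t)}\le1. \tag{2.1}$$
The upper bound is Chernoff's. The lower bound follows from Stirling's formula, counting paths by their number of turns. By (2.1) and strict concavity, at least half of this weight comes from paths within $\sqrt t\log N$ of the chord.

**Several paths.** In the *$\lambda$-process*, with law $\mathbf P_\lambda$, particles move as independent $\lambda$-walks, except that two particles in one pair both keep their heights. Checking one vertex gives
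$$\operatorname{wt}(X)=\mathbf P_\lambda(X)\,e^{-2\Lambda(\lambda)O_{<k}}\prod_i\frac{\mathsf r_\lambda(t_1,u_i)}{\mathsf r_\lambda(t_2,u_i')}. \tag{2.2}$$
Because $\Delta<1$, we have $\Lambda(\lambda)\ge\eta:=\log(b+c)>0$.

**Lemma 2.1.** *Summing over ordered configurations from $u$ to $u'$ in time $t$,*
$$\sum\operatorname{wt}(X)\,e^{2\eta O_{<k}}\le k^k\exp\sum_i t\,g\big((u_i'-u_i)/t\big).$$

*Proof.* Divided by $(b+c)^{kt}$, these weights define the process that swaps the contents of each pair with probability $b/(b+c)$. Let $p_t$ be its one-particle kernel. For $\phi\ge0$ we have Liggett's inequality $\mathbb E\prod_i\phi(X_i(t))\le\prod_i(p_t\phi)(u_i)$. It follows step by step from $yz\le(py+(1-p)z)((1-p)y+pz)$.

Put $d_{ij}=tg((u_j'-u_i)/t)$, with $g=-\infty$ outside $[-1,1]$. By concavity, the identity is an optimal assignment for $(d_{ij})$. Linear programming duality gives numbers $\pi_j$ with $d_{ij}+\pi_j\le d_{ii}+\pi_i$. Take $\phi=\sum_je^{\pi_j}\mathbf 1_{u_j'}$ and use (2.1). ∎

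## 3. One extra row and one extra column

Put $z_1(x)=\frac{\sin(\theta-x)}{\sin(\kappa-\theta+x)}$ and $z_2(x)=\frac{\sin x}{\sin(\kappa-x)}$. Then $(1-bz_1)(1-bz_2)=c^2z_1z_2$, with both factors positive. Hence $z_1=e^{\lambda-\Lambda}$ and $z_2=e^{-\lambda-\Lambda}$, where $\lambda=\lambda(x)$ decreases from $+\infty$ to $-\infty$. Define
$$U(x)=\frac{\sin\alpha x}{\sin\alpha(\theta-x)},\qquad \Psi(\lambda)=\log\frac{U(x)\sin(\theta-x)}{\sin x},\qquad F=\lambda-\Lambda-\Psi .$$
The $x$-derivatives of $\log z_1$, $\log z_2$ and $\Psi$ are $-\Phi(\theta-x)$, $\Phi(x)$ and $-\Xi(x)$. It follows that $\Lambda'(\lambda(x))=v(x)$ and $F'(\lambda)=m(\Lambda'(\lambda))$. Let $v_*=v(\theta/2)$.

For $x\le y$, put $\lambda_1=\lambda(x)$, $\lambda_2=\lambda(y)$ and $\vartheta=\lambda_1-\lambda_2$, and assume $\vartheta\le1$. Let $\mu$ be the measure on bi-infinite paths $X_0$ that gives a segment the mass $\mathsf l_{\lambda_1}(\text{start})\cdot\text{weight}\cdot\mathsf r_{\lambda_2}(\text{end})$. At any time, $X_0$ has intensity $\mathsf l_{\lambda_1}\mathsf r_{\lambda_2}$. Its future is a $\lambda_2$-walk and its past is a reversed $\lambda_1$-walk. Our observable is
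$$W=\int\mathbf 1\{X_0>X_1\text{ on }[1,2N]\}\,\omega^{O_0}\,d\mu .$$
Paths with $X_0(N)>N$ miss the square. Let $W^\circ$ be the integral restricted to $X_0(N)\le N$.

In this section $\lambda$ is unrestricted, and all constants are at most $C_0e^{C_0|\lambda|}$. This holds because $x$, $\theta-x$, $\Lambda''$ and the entries of $\rho_\lambda$ are at least $e^{-2|\lambda|}/C_0$.

**Proposition 3.1.** *Let $d=\operatorname{dist}(\theta/2,[x,y])>0$. Then*
$$\mathbb EW=\frac{1+O(\vartheta/d)}{2\vartheta}\,e^{-N(F(\lambda_1)-F(\lambda_2))}\qquad(x<y), \tag{3.1}$$
$$\mathbb EW^\circ=\tfrac N2\big(1-v-m(v)\big)+O(1/d)\qquad(x=y). \tag{3.2}$$
*The homogeneous partition functions satisfy $Z_{n+1}/Z_n\asymp\mathfrak f^{2n}$, where $\mathfrak f=\alpha\sin(\kappa-\theta)/\sin\alpha\theta$.*

*Proof.* **Step 1: the ratio of partition functions.** Give the original rows parameter $0$ and the original columns parameter $\theta$. Add a bottom row with parameter $x$ and a right column with parameter $y$. The new outermost path either goes around the old square, or enters it in some column $i$ and leaves it in some row $j$. Relative to going around, the second case has weight
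$$\frac{\sin\kappa\,\sin(y-x)}{\sin(\kappa-\theta+x)\sin(\kappa-y)}\,z_1(x)^{N-i}z_2(y)^{j-1}\times(\text{weight inside the square}).$$

The same ratio holds under $\mu$. Indeed, $\mu(X_0(N)>N)$ is the geometric sum of $\mathsf l_{\lambda_1}\mathsf r_{\lambda_2}$ over the edges with midpoints $(i,\frac12)$, $i>N$. Its common ratio is $z_1(y)/z_1(x)$, and
$$\frac{z_1(y)}{z_1(x)-z_1(y)}=\frac{\sin(\theta-y)\sin(\kappa-\theta+x)}{\sin\kappa\,\sin(y-x)} .$$
By harmonicity, the values of $\mathsf r_{\lambda_2}$ on the south and east edges of the vertex $(N,1)$ have ratio $c/(1-bz_2(y))=\sin(\kappa-y)/\sin(\theta-y)$. These two identities give the claimed ratio.

Following [ZJ], write
$$\Phi(z)=\int_{\mathbb R} e^{-zs}w(s)\,ds,\qquad w(s)=\frac{1-e^{-(\pi-\kappa)s}}{1-e^{-\pi s}} .$$
Let $e_x(s)=e^{xs}$ and $L(p)=\int p\,e^{-ys}w\,ds$. Let $\Pi$ be the orthogonal projection onto polynomials of degree less than $N$ for the weight $e^{-\theta s}w$. Taking a Schur complement in the confluent form of (IK) gives
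$$\mathbb EW=\mu(X_0(N)>N)\Big(\frac{\sin(\theta-x)\sin y}{\sin x\sin(\theta-y)}\Big)^N\frac{D}{\Phi(y-x)},\qquad D=L(e_x-\Pi e_x). \tag{3.3}$$

**Step 2: estimating $D$.** The quantity $D$ is invariant under $(x,y)\mapsto(\theta-y,\theta-x)$, so assume $x<y<\theta/2$. The weight $w_0(s)=(1+e^{-\kappa s})^{-1}$ satisfies $w_0\asymp w$ and has Laplace transform $\Phi_0(z)=\alpha/\sin\alpha z$. Summing a geometric series gives
$$\Phi_0(y-x)=\sum_{n\ge0}\psi_n(x)\psi_n(\theta-y),\qquad \psi_n(z)=\frac{\sqrt{\alpha\sin\alpha\theta}\;U(z)^n}{\sin\alpha(\theta-z)} .$$
Therefore the polynomials defined by $e_z=\sum_n\psi_n(z)p_n$ are orthonormal for $e^{-\theta s}w_0$. They are Meixner–Pollaczek polynomials.

The map $U$ sends the strip $\frac{\theta-\kappa}2<\operatorname{Re}z<\frac\theta2$ conformally onto the unit disc. In the variable $U$, the sequence $L(p_n)-\psi_n(\theta-y)$ has generating function
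$$\text{const}\cdot\sin\alpha(\theta-z)\,(\Phi-\Phi_0)(y-z).$$
Put $y'=y+\frac12\min(d,\pi-\kappa)$. On the disc $|U|\le U(y')$ we have $\operatorname{Re}z\le y'$, so the last factor is analytic and bounded. Also $|\sin\alpha(\theta-z)|=\sin\alpha\theta\,|1+2U\cos\alpha\theta+U^2|^{-1/2}$ has bounded averages over circles. Cauchy's estimate gives
$$|L(p_n)-\psi_n(\theta-y)|\le CU(y')^{-n}.$$

Let $r=\sum_{n\ge N}\psi_n(x)p_n$, so that $D=L(r)-L(\Pi r)$. Then
$$L(r)=(U(x)/U(y))^N\big(\Phi_0(y-x)+O(1/d)\big).$$
Since $w\asymp w_0$, we have $\|\Pi r\|\le C\|r\|\le CU(x)^Nd^{-1/2}$. On polynomials of degree less than $N$, the functional $L$ has norm at most $CU(y)^{-N}d^{-1/2}$. Thus (3.3) becomes
$$\mathbb EW=\mu(X_0(N)>N)\,e^{N(\Psi(\lambda_1)-\Psi(\lambda_2))}\big(1+O(\vartheta/d)\big).$$

Summing the intensity at time $N$ gives
$$\mu(X_0(N)>N)=\frac{1+O(\vartheta)}{2\vartheta}\,e^{-N(\vartheta-\Lambda(\lambda_1)+\Lambda(\lambda_2))}.$$
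This proves (3.1). Subtracting $\mu(X_0(N)>N)$ and letting $y\downarrow x$ proves (3.2).

Finally, (IK) gives $Z_{n+1}/Z_n=\sin^{2n+1}(\kappa-\theta)\,h_n/(n!)^2$, where $h_n$ is the least squared norm of a monic polynomial of degree $n$. Comparison with $w_0$ gives $h_n\asymp(n!)^2(\alpha/\sin\alpha\theta)^{2n}$. ∎

**Corollary 3.2.** *Let $h=v^+-v^-\in(0,1/C)$ and $v_*\notin(v^-,v^+)$. For $z\ge0$,*
$$\mathbb P\big(\xi(v^+)+\xi(v^-)\le-z\big)\le\exp(C+CNh^3-hz/C).$$

*Proof.* Choose $\lambda_1,\lambda_2$ so that $\Lambda'(\lambda_1)-\Lambda'(\lambda_2)=h/4$ and $\Lambda(\lambda_1)-\Lambda(\lambda_2)=\vartheta(v^++v^-)/2$. Then $\vartheta\asymp h$ and $d\ge h/C$.

The path $X_1$ lies below its support lines of slopes $v^\pm$. Start the probe between $C/h$ and $2C/h$ above their intersection. In each time direction it drifts away from the lower line at speed at least $h/4$. By the exponential martingale inequality, it stays at least 2 above the lower line with probability at least $\frac12$. Hence
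$$W\ge\frac{e^{-C}}{\vartheta}\exp\Big(-\frac\vartheta2\sum_\pm\big(\xi(v^\pm)+Nm(v^\pm)\big)\Big).$$
Taylor's formula gives $F(\lambda_1)-F(\lambda_2)=\frac\vartheta2\sum_\pm m(v^\pm)+O(h^3)$. Apply (3.1) and Markov's inequality. ∎

## 4. The replacement for monotonicity

Call boundary data on an interval of length $t$ *$\varphi$-flat* if $|u_i'-u_i-vt|\le\varphi t$ for all $i$, and
$$f(s)\le\min\{u_k+(v+\varphi)(s-t_1),\ u_k'-(v-\varphi)(t_2-s)\}. \tag{4.1}$$

**Lemma 4.1.** *Let $k\le K$, and assume one of the following:*

- *(G) $I=[K+1,2N-K]$. In this case set $\varphi=1$ and $v=0$.*
- *(F) The data are $\varphi$-flat, with $t^{-1/2}\le\varphi\le N^{-1/C}$.*

*Put $E=\varphi^2t$ and $\mathrm{err}=E^{3/4}\,\mathrm{polylog}$. The data determine concave polygons $\gamma_i$ from $u_i$ to $u_i'$, with slopes in $[v-\varphi,v+\varphi]$, any two of which differ by no more than their endpoints do. With*
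$$H=\max_{i\le k}\max_{s<s'}\frac{|(X_i-\gamma_i)(s')-(X_i-\gamma_i)(s)|^2}{s'-s},$$
*they satisfy*
$$\sum_X\operatorname{wt}(X)\,e^{2\eta O_{<k}+H/C}\le e^{\sum_i\mathcal S(\gamma_i)+\mathrm{err}},\qquad Z\ge e^{\sum_i\mathcal S(\gamma_i)-\mathrm{err}}. \tag{4.2}$$

*Proof.* **The mesh.** Put $L=t/\sqrt E$. Let $\hat\gamma$ be the least concave majorant of $f$ and the two endpoints of path $k$. Form a mesh from:

- the ends of $I$, and points spaced $L$ apart;
- the nearest vertices of $\hat\gamma$ on both sides of each of these points;
- the points at dyadic distances from the ends.

It has $O(\sqrt E+\log N)$ points. Let $\gamma_i$ be the least concave majorant of the endpoints of path $i$ and of $f$ restricted to the mesh.

Between consecutive selected vertices, either $\hat\gamma$ is linear or the distance is at most $L$. So at distance $s$ from the nearer end,
$$f\le\hat\gamma\le\gamma_k+2\varphi\min(s,L)\le\gamma_k+2E^{1/4}\sqrt s. \tag{4.3}$$

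**Upper bound.** Add two arbitrary times to the mesh, and let $P_i$ interpolate $X_i$ on it. The polygon $\gamma_i$ maximizes $\mathcal S$ on the convex set of functions that have its endpoints and lie above its kinks. This set contains $P_i$. Strong concavity at the midpoint of $P_i$ and $\gamma_i$ gives
$$\mathcal S(P_i)\le\mathcal S(\gamma_i)-\frac1C\int(P_i'-\gamma_i')^2 .$$
By Cauchy–Schwarz, the integral dominates the ratio in $H$ at the two added times. Apply Lemma 2.1 on each mesh interval, and sum over the mesh values and the two times. Each mesh point costs a factor $N^{Ck}$.

**Lower bound.** In case (G), put $\psi=10L$. In case (F), put $s_0=\sqrt E(K\log N)^4$ and $\psi=100E^{1/4}\sqrt{s+s_0}\,\log N$, interpolated linearly on the mesh. Let $\tilde\gamma_i=\gamma_i+(k+1-i)\psi$, and let $Y_i'$ be a path within distance 2 of $\tilde\gamma_i$.

Let $\bar X_i$ be the highest single path from $u_i$ to $u_i'$, and let $X^\circ$ be any admissible configuration. Then
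$$Y_i=\min\{Y_i',\ \max(X_i^\circ,\bar X_i-2i)\}$$
is admissible. We keep its mesh values and resample it on some of the mesh intervals.

*Case (F).* We have $Y_i=Y_i'$ at distance at least $s_0$ from the ends. On each mesh interval there, of length $t'$, resample within $\sqrt{t'}\log N\le\psi/10$ of the chord. By (4.3), this creates no crossings or contacts.

By (2.1), the logarithm of the resulting weight is at least $\sum_i\mathcal S(\tilde\gamma_i)-\mathrm{err}$. The unresampled ends cost $O(ks_0)$. Since $\int\psi'=0$, Taylor's formula gives
$$\mathcal S(\gamma_i)-\mathcal S(\tilde\gamma_i)\le C\int\big(k\varphi|\psi'|+k^2\psi'^2\big)\le\mathrm{err}.$$

*Case (G).* Resample $Y_i$ freely on the mesh intervals where $\tilde\gamma_i\le\bar X_i-10L$. The new path stays within $L+2$ of $\tilde\gamma_i$, so again there are no new crossings or contacts. Rounding costs $O(\sqrt L)$ per interval.

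The function $\bar X_i-\gamma_i$ is unimodal up to $O(1)$. So the remaining intervals form at most two segments, on which $Y_i$ and $\gamma_i$ are within $CkL$ of $\bar X_i$. On such a segment, of length $t'$, the path $Y_i$ has $O(kL)$ turns. Its weight, including contacts, is therefore at least $b^{t'}e^{-CkL}$. By Hölder continuity of $g$, the action of $\gamma_i$ there is at most $t'\log b+C\sqrt{tkL}$. All these errors are at most $\mathrm{err}$. ∎

Under the Gibbs law, (4.2) gives
$$\mathbb P\big(2\eta O_{<k}+H/C>O_k\log\omega+2\,\mathrm{err}+z\big)\le e^{-z}. \tag{4.4}$$
In case (F), we have $g(\gamma_i')\ge\Lambda(\lambda)-\lambda\gamma_i'-C\varphi^2$. With (2.2), this gives for every event $A$
$$\mathbb P(A)\le e^{E\,\mathrm{polylog}}\;\mathbf E_\lambda\big[e^{-2\eta O_{<k}}\omega^{O_k};\ A,\ X_k>f\big]. \tag{4.5}$$
We apply these bounds to all $k$ and all admissible intervals simultaneously, by a union bound.

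**Lemma 4.2 (cascade).** *Let $K/C\le k\le K$, $j\le k/2$, $z\ge0$ and $I_1\subset\dots\subset I_k$. Suppose that*
$$\eta\,O_{<l}(I_l)\le O_l(I_l)\log\omega+z\qquad\text{for }j<l\le k .$$
*Then $O_j(I_j)\le2z/\eta$.*

*Proof.* Put $n_l=O_{<l}(I_l)$, so $n_{l+1}\ge n_l+O_l(I_l)$. If $n_l>2z/\eta$, the hypothesis gives $n_{l+1}\ge(1+1/C)n_l$. So if the conclusion fails, then $n_k\ge(1+1/C)^{k/2-1}$. This contradicts $n_k\le2NK$. ∎

Once $O_j$ is bounded in this way, (4.4) also bounds $H$ for the top $j$ paths.

## 5. The arctic curve and local regularity

**Proposition 5.1.** *We have $m''>0$. For each $\mathcal V$ there is $\delta\in(0,\frac1{100})$ such that, with probability at least $1-e^{-N^{4/5}}$,*
$$|\xi(v)|\le N^{1-3\delta},\qquad|X_j(\tau)-N\Gamma(\tau/N)|\le N^{1-3\delta}$$
*for all $v\in\mathcal V$, $\tau\in-Nm'(\mathcal V)$ and $j\le K/2$.*

This contains part (i) of the theorem.

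*Proof.* **Lower bound on $\xi$.** Let $\ell=c_0\log N$, with $c_0>0$ so small that the constants of Section 3 are at most $N^{1/1000}$ for $|\lambda|\le\ell+1$. Apply Corollary 3.2 with $z=N^{0.95}$ on a grid of slopes of spacing $N^{-1/10}$ through $v_*$. The function $\xi$ is $CN$-Lipschitz. So outside probability $e^{-N^{0.84}}$,
$$\xi(\Lambda'(\lambda))\ge-N^{0.96}\qquad(|\lambda|\le\ell). \tag{5.1}$$

**Upper bound on the integral of $\xi$.** Let $k=K/2$. Use (4.4) in case (G) with $z=N^{0.81}$, and Lemma 4.2. Outside probability $Ke^{-N^{0.81}}$, we get $O_k\le N^{0.82}$ and $|X_j-\gamma_i|\le N^{0.92}$ for all $i,j\le k$.

Deleting the top $k$ paths leaves a domain-wall configuration of size $N-k$. The parts of the deleted paths outside $I$ have total weight $e^{O(K^2)}$. By (4.2) and Proposition 3.1,
$$\mathbb P\Big(O_k\le N^{0.82},\ \sum_i\mathcal S(\gamma_i)\le2kN\log\mathfrak f-N^{0.9}\Big)\le\frac{Z_{N-k}}{Z_N}\,\mathfrak f^{2kN}e^{-N^{0.9}+CN^{0.82}}\le e^{-N^{0.89}} .$$
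So we may assume that some $\gamma=\gamma_i$ has $\mathcal S(\gamma)\ge2N\log\mathfrak f-N^{0.9}$.

Define $\lambda(\tau)$ by $\Lambda'(\lambda)=\gamma'$, truncated to $[-\ell,\ell]$. Use $g(\gamma')\le\Lambda(\lambda)-\lambda\gamma'$ and integrate by parts:
$$\mathcal S(\gamma)\le2N\Lambda(-\ell)-\int_{-\ell}^{\ell}\max_\tau\big(\gamma(\tau)-\Lambda'(\lambda)\tau\big)\,d\lambda+O(K\ell).$$
The formulas of Section 3 give $F(\ell)=-\log\mathfrak f+O(e^{-\ell})$ and $(2\Lambda+F)(-\ell)=\log\mathfrak f+O(e^{-\ell})$. Therefore
$$\int_{-\ell}^{\ell}\xi(\Lambda'(\lambda))\,d\lambda\le CN^{1-c_0}+N^{0.93}.$$
With (5.1) and the Lipschitz bound, this gives $|\xi|\le N^{1-c_1}$ on compact sets, for some $c_1>0$. In particular, $m$ is a limit of convex functions, so it is convex.

**Strict convexity.** The functions $\Phi(x)$, $\Phi(\theta-x)$ and $\Xi(x)$ are the Laplace transforms of $w(s)$ times
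$$1,\qquad e^{(\theta-\kappa)s},\qquad\frac{e^{\theta s}-1}{e^{\kappa s}-1},$$
respectively. If $m''$ vanished somewhere, a nontrivial combination of the three transforms would have a triple zero. The same combination of the displayed functions would then change sign at least three times. Multiplying by $e^{\kappa s}-1$ would give a nonzero combination of four real exponentials with four zeros, counted with multiplicity. This is impossible, so $m''>0$.

Finally, $\gamma$ is concave and its Legendre transform is within $N^{1-c_2}$ of $Nm$ on compact sets, for some $c_2>0$. Hence $\gamma$ is within $CN^{1-c_2/2}$ of $N\Gamma(\cdot/N)$ on $-Nm'(\mathcal V)$. Use $|X_j-\gamma|\le N^{0.92}$. ∎

Fix $\delta$ for a slightly larger interval than $\mathcal V$. Put
$$T=N^{2\delta},\qquad\mathcal W=[\tau_0-N^{1-\delta},\ \tau_0+N^{1-\delta}].$$
Cut time into *blocks* of length $T$.

**The system with a straight probe.** For $|v-v_*|\ge N^{-1/3}$, take $\lambda_1=\lambda_2=\lambda$ and define
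$$d\mathbb Q=\mathbf 1\{X_0>X_1,\ X_0(0)\le5N\}\,\omega^{O_0}\,d\mu\,d\mathbb P .$$
By (3.2), $\mathbb Q$ has mass of order $N$. It has the Gibbs property, with $X_0$ as top path. So (4.4) and Lemma 4.2 give $O_0\le N^{0.76}$ outside a negligible set. On this event, $d\mathbb Q\le e^{CN^{0.76}}d\mu\,d\mathbb P$.

Consequently, outside a $\mathbb Q$-negligible set, the conclusions of Proposition 5.1 hold and $X_0$ stays within $N^{0.95}$ of a line of slope $v$. Since $m''>0$, this implies
$$X_0-X_1\ge N^{1-2\delta}/C\qquad\text{outside }\mathcal W. \tag{5.2}$$

**Proposition 5.2.** *Under $\mathbb P$ or $\mathbb Q$, the following holds outside a negligible set. For the top $K/C$ paths, and all $s<s'\le s+5T$ within $2N^{1-\delta}$ of $\tau_0$,*
$$|X_j(s')-X_j(s)-v(s'-s)|\le T^{\varepsilon/10}\sqrt{s'-s},\qquad O_j([s,s'])\le T^{\varepsilon/10}.$$

*Proof.* Let $\mathcal F(k,t,\varphi)$ be the statement that the top $k$ paths satisfy $|X_j(s')-X_j(s)-v(s'-s)|\le\varphi t$ whenever $|s'-s|\le t$. Initially $\mathcal F(K/2,N^{1-\delta},CN^{-\delta})$ holds on any fixed dilate of $\mathcal W$.

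Assume $\mathcal F(k,t,\varphi)$, with $E=\varphi^2t$ at least a positive power of $N$. Take an interval of length $t$, and put $\varphi'=5K\varphi$. Cut its left quarter into $K$ equal pieces, numbered from the inside.

Maximize $X_j(s)-(v+\varphi')s$ over the times from the start of piece $j$ to the end of the interval. By $\mathcal F$, the maximizer lies in piece $j$. Do the same on the right. This gives nested intervals $I_j$ containing the middle half, and the data of the top $j$ paths on $I_j$ are $\varphi'$-flat.

By (4.4) and Lemma 4.2, for $j\le k/2$ we have on the middle half
$$O_j\le E^{4/5},\qquad|X_j(s')-X_j(s)-v(s'-s)|\le\varphi'|s'-s|+\sqrt{E^{4/5}|s'-s|}. \tag{5.3}$$
Thus $\mathcal F(k/2,\,E^{4/5}/\varphi'^2,\,2\varphi')$ holds on the window shortened by $t$, and $E$ is replaced by $4E^{4/5}$.

After boundedly many steps, $E$ is a positive power of $N$ smaller than $T^{\varepsilon/10}$. Throughout, $\varphi'\le T^{-1/2}\,\mathrm{polylog}$, so $t\ge10T$. Now (5.3) gives the claim. ∎

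## 6. Contacts are rare

In this section $k\le K$ and $t\ge N^{1/C}$. A quantity is *tiny* if it is $O(\exp(-t^{1/25}))$. The *gaps* are $X_i-X_{i+1}$ for $i<k$, together with $X_k-f$ when there is a floor.

**Lemma 6.1.** *The $\lambda$-process can be coupled with independent Brownian motions $B_i$ of drift $v$ and variance $\sigma^2$, started at the same points, as follows. Outside an event of tiny probability, $|X_i-B_i|\le t^{1/3}$ on $[0,t]$ for as long as $O_{<k}\le t^{1/10}$.*

*Proof.* Solve the Poisson equation for the direction chain. This writes $X_i(\tau)-v\tau$ as a martingale with bounded increments, plus $O(1+O_{<k})$. Given the past, the next increments of these martingales are independent. Embed them in independent Brownian motions by Skorokhod's method.

The clock increments have exponential tails. A second Poisson equation and the martingale Bernstein inequality show that each clock is within $t^{0.55}$ of $\sigma^2\tau$, outside tiny probability. Brownian oscillations over times $t^{0.55}$ exceed $t^{1/3}/2$ with tiny probability. ∎

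Call a block *$j$-near* if $X_j-X_{j+1}\le T^{2/5}$ somewhere in it.

**Lemma 6.2.**

**(a)** *Fix a function $\hat f$ and an interval of length $t^{1-\varepsilon/2}$. Let $A$ be the event that at every time of this interval, either $|X_k-\hat f|$ or some $X_i-X_{i+1}$ with $i<k$ is at most $2t^{1/2-\varepsilon}$. Then*
$$\mathbf E_\lambda[e^{-2\eta O_{<k}};A]\le\exp(-t^{\varepsilon/2}/2).$$

**(b)** *Fix $k$ and a floor $f=X_{k+1}$. Let $\mathcal N$ count the blocks of a given interval that are $j$-near for some $j\le k$. Then*
$$\mathbf E_\lambda[e^{-2\eta O_{<k}+\mathcal N/C};\ X_k>f]\le C.$$

*Proof.* Regard $e^{-2\eta}$ as the probability of surviving a contact.

(a) Cut the interval into stretches of length $t^{1-\varepsilon}$. By Lemma 6.1, the conditional probability of surviving a stretch and satisfying the condition at its end is $O(kt^{-\varepsilon/2})\le\frac12$.

(b) Kill the process also when $X_k\le f$. Fix a block $J$, and condition at the start of the preceding block. Let $p$ be the probability of surviving both blocks with $J$ near. By Lemma 6.1, for some $j$, the $j$-th Brownian gap falls below $2T^{2/5}$ in $J$ with probability at least $p/k$, up to a tiny error.

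Lower $B_1,\dots,B_j$ by $3T^{2/5}$, linearly during the preceding block. The Cameron–Martin density is $1+o(1)$ outside tiny probability. The gap now falls below $-T^{2/5}$, which forces killing, by Lemma 6.1.

So the killing probability is at least $p/2k$, up to a tiny error. Multiplying by $1+1/2k$ at each near block therefore gives a supermartingale along alternate blocks, up to tiny errors. Combine even and odd blocks by Cauchy–Schwarz. ∎

Call boundary data *regular at scale $t$* if:

- $t\le|I|\le Ct$;
- consecutive endpoints are at least $t^{1/2-\varepsilon}$ apart;
- the data with floor $f+t^{1/2-\varepsilon}$ are $t^{2\varepsilon-1/2}$-flat.

**Lemma 6.3.** *The following hold uniformly over regular data.*

**(a)** *The Gibbs law conditioned on $O_1=\dots=O_k=0$ can be coupled with Brownian bridges of variance $\sigma^2$, conditioned to stay ordered above $f$, so that they differ by $o(\sqrt t)$ with probability $1-o(1)$.*

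**(b)** *If $j<k$ and $J\subset I$ is at distance at least $t^{9/10}$ from the ends, then*
$$\mathbb E\big[e^{\eta O_{<k}}\omega^{-O_k};\ O_j(J)\ge1\big]\le2t^{-1/20}\,\mathbb P\big(\min_J(X_j-X_{j+1})\le t^{2/5}\big)+\text{negligible}.$$

*Proof.* Put $t'=t^{9/10}$ and $r=3|I|^{1/3}$. Let $\mathbb B$ be the law of independent Brownian bridges from $u$ to $u'$. Let $A_z$ be the event that all gaps exceed $z$ throughout $I$.

Confine bridge $i$ to within $t^{1/2-\varepsilon}/4$ of the tent in (4.1), formed with $u_i,u_i'$. The small-ball bound and the Cameron–Martin formula give
$$\mathbb B(A_r)\ge\exp(-t^{5\varepsilon}). \tag{6.1}$$

**Transfer to Brownian bridges.** Let $A$ be an event depending on $[t_1,t_2-t']$, and let $A^+$ be its $|I|^{1/3}$-neighbourhood. We claim that, for a constant $C_*$ depending only on the data,
$$\sum_{X\in A}\operatorname{wt}(X)e^{\eta O_{<k}}\le C_*\big[(1+o(1))\,\mathbb B(A^+\cap A_{-r})+\text{tiny}\big], \tag{6.2}$$
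$$\sum_{X\in A^+,\ \text{no contacts}}\operatorname{wt}(X)\ge C_*\big[(1-o(1))\,\mathbb B(A\cap A_r)-\text{tiny}\big]. \tag{6.3}$$

Use (2.2). In (6.2) each contact still carries a factor at most $e^{-\eta}$, so we may assume $O_{<k}\le t^{1/10}$. Apply Lemma 6.1 up to time $t_2-t'$.

During the last $t'$ steps, we may assume that no particle deviates from its drift by more than $\sqrt{t'}\,t^{1/35}$. This is much less than $t^{1/2-\varepsilon}$. Particles that end at $u'$ then meet neither each other nor the floor in that period. So the endpoint condition becomes a product of $k$ transition probabilities of the $\lambda$-walk.

By the local limit theorem in the moderate deviation range, each of these equals $2\rho_\lambda^2$, evaluated at the final edge, times the Gaussian density, up to a factor $1+O(t^{-1/20})$. Replacing the starting point $X_i$ by $B_i$ changes that density by another such factor. The product of the Gaussian densities turns the Brownian motions into bridges.

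All discarded probabilities are $O(\exp(-t^{1/20}))$, while the Gaussian density from $u$ to $u'$ is at least $\exp(-t^{5\varepsilon})$. This proves (6.2) and (6.3).

**Lifting.** Consider the trapezoid that vanishes at the ends of $I$ and equals 1 on $[t_1+t',t_2-t']$. Add to each bridge at most $t^{0.39}$ times this function. By the Cameron–Martin formula, probabilities change by a factor $1+o(1)$ and a tiny error. On the two end stretches, all gaps exceed $t^{1/2-\varepsilon}/2$ outside tiny probability.

Lifting bridge $i$ by $2r(k+1-i)$ therefore maps $A_{-r}$ into $A_r$, up to a tiny set. With (6.1), this gives $\mathbb B(A_{-r})=(1+o(1))\mathbb B(A_r)$. Now (6.2), (6.3) and Strassen's theorem prove (a).

For (b), a contact in $J$ corresponds in (6.2) to $\min_J(B_j-B_{j+1})\in(-r,r)$. After the lift, this minimum lies in $(r,3r)$. Lift the top $j$ bridges further by $2rn$, for $0\le n\le t^{1/20}$. The images are disjoint subsets of $A_r\cap\{\min_J(B_j-B_{j+1})\le t^{0.39}\}$.

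Apply (6.3) to this set and divide by $Z$. Since $Z\ge\frac12C_*\exp(-t^{5\varepsilon})$, the tiny errors stay negligible. ∎

**Corollary 6.4.** *Fix $j$, a block $J$ meeting $\mathcal W$, and an event $G$. Let $G'$ consist of the configurations whose heights are all within $10T$ of those of some member of $G$. Then*
$$\mathbb P(O_j(J)\ge1,\ G)\le T^{-1/25}\,\mathbb P(J\text{ is }j\text{-near},\ G')+\text{negligible}.$$
*The same holds for $\mathbb Q$, including $j=0$.*

*Proof.* Take $k=K/C$ within the range of Proposition 5.2. Call a time *separated* if the top $k$ paths are at least $2T^{1/2-\varepsilon}$ apart.

By Proposition 5.2 and the choice of maximizers in its proof, each nearby block lies in an interval with flat data and $E\le CT^{\varepsilon/5}$. There $\omega^{O_k}\le\exp(CT^{\varepsilon/10})$. By (4.5) and Lemma 6.2(a), each such block contains a separated time, outside a negligible set.

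Let $t_1$ be the first separated time in the second block to the left of $J$. Let $t_2$ be the last one in the second block to its right. This is a stopping interval. By Proposition 5.2, the data of the top $l$ paths on it are regular at scale $T$ for every $l<k$, outside a negligible set.

If $O_j(J)\ge1$, then Lemma 4.2 with $z=0$ gives some $l\in(j,k)$ with $e^{\eta O_{<l}}\omega^{-O_l}\ge1$. Sum Lemma 6.3(b) over $l$, using only those exterior configurations that have a completion in $G$. Every completion of such an exterior lies in $G'$. ∎

## 7. Proof of part (ii)

Let $\bar B$ be an independent stationary two-sided $\lambda$-walk, with its drift subtracted and $\bar B(\tau_0)=0$. Define
$$\bar\xi(v)=\mathbb E_{\bar B}\max_\tau\big(X_1(\tau)-v\tau-\bar B(\tau)\big)-Nm(v).$$
This does not depend on the pinning time, and $\bar\xi(v)\ge\xi(v)$.

**Proposition 7.1.** *If $|v-v_*|\ge N^{-1/3}$, then $\mathbb E\,\bar\xi(v)=O(T^{2/5}+|v-v_*|^{-1})$.*

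*Proof.* We first bound the mass of probes that touch $X_1$. Among the blocks meeting $\mathcal W$, let $\mathcal C$ count those containing a contact of $X_0$ and $X_1$, and let $\mathcal N$ count the $0$-near ones. By (5.2), contacts elsewhere are negligible. Corollary 6.4 gives
$$\mathbb Q[\mathcal C]\le T^{-1/25}\,\mathbb Q[\mathcal N]+o(1).$$
Lemma 6.2(b), applied to the probe alone, and Proposition 5.2 show that outside a negligible set
$$\mathcal N\le CO_0+\log^2N\le CT^{\varepsilon/10}\mathcal C+\log^2N .$$

The measure $\mu$ is the sum of the even translates of a pinned stationary walk. For a given walk and a given $X_1$, at most $T^{2/5}$ translates lie above $X_1$ and come within $T^{2/5}$ of it. Hence $\mathbb Q(\mathcal N\ge1)\le\mathbb Q[\mathcal C]+T^{2/5}+o(1)$.

Combining these three bounds gives $\mathbb Q[\mathcal C]\le T^{-1/30}(\mathbb Q[\mathcal C]+T^{2/5})$. Therefore $\mathbb Q(O_0\ge1)\le T^{2/5}$.

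For a pinned walk $B$, the number of even translates that stay above $X_1$ without contact and have height at most $N$ at time $N$ is
$$\tfrac12\big(N-B(N)-\max(X_1-B)\big)+O(1).$$
Taking expectations,
$$\mathbb EW^\circ=\tfrac N2\big(1-v-m(v)\big)-\tfrac12\mathbb E\,\bar\xi(v)+O(T^{2/5}).$$
Compare with (3.2). ∎

Suppose $|v-v_*|\ge N^{-1/3}$. Take three slopes $v_1=v,v_2,v_3$, spaced $N^{-1/3}$ apart and moving away from $v_*$. Each sum $\xi(v_i)+\xi(v_j)$ with $i\ne j$ has mean at most $CN^{1/3}$, by Proposition 7.1. Its negative part also has mean at most $CN^{1/3}$, by Corollary 3.2.

So the three sums are $O(N^{1/3})$ in $L^1$, and so is their linear combination $\xi(v)$. For the remaining $v$, interpolate and extrapolate the convex function $\xi+Nm$ from slopes at distance $O(N^{-1/3})$. This proves (ii).

## 8. Proof of part (iii)

Pass to a subsequence along which $v_N$ converges, and put
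$$Y_j(s)=N^{-1/3}\big(X_j(\tau)-Nm(v)-v\tau\big),\qquad\tau=\tau_0+N^{2/3}s .$$
By (ii), for each fixed $w$ and large $N$,
$$\mathbb E\Big|\sup_s\big(Y_1(s)-ws\big)-\tfrac12qw^2\Big|\le C, \tag{8.1}$$
with $C$ independent of $w$.

Call an event *likely* if its probability is arbitrarily close to 1 for large $N$, once the constants in it are large enough. Consider the statement

**(H$_k$)** For each $R$, it is likely that $Y_k\ge-C$ somewhere in $[R,R']$ and somewhere in $[-R',-R]$.

Comparing (8.1) at $w$ and $w\pm1$ shows that the maximizer for slope $w$ is likely within $C$ of $-qw$. This proves (H$_1$). We now assume (H$_k$), and prove tightness of the top $k$ curves and (H$_{k+1}$).

**Step 1: there are no contacts on compact sets.** Suppose that $\sup Y_1\le C$ and that $Y_k\ge-C$ at two distant times. Maximize $Y_k(s)-(2C+1)s$ over the times after the first one, and proceed symmetrically at the second. The maximizers are within distance 1 of these times. They bound an interval with flat data and $E=O(1)$, and $Y_k\ge-C$ at its ends.

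Fix $R_0$, and fix $n$ with $T^{n/30}>N^2$. For $R_0<\dots<R_n$ and $0\le l\le n$, let $G_l$ be the following event: $\sup Y_1\le C+l$, and $Y_k\ge-C-l$ somewhere in each interval $\pm[R_i+2,R_{i+1}-1]$. Then $G_0$ is likely, and $G_l'\subset G_{l+1}$.

Among the blocks meeting $[-R_l,R_l]$, let $\mathcal C_l$ count those with a contact of some index $j\le k$. Let $\mathcal N_l$ count those that are $j$-near for some $j\le k$. On $G_{l+1}$, a flat interval as above lies between the $l$-th and $(l+1)$-st windows. By (4.5), Lemma 6.2(b) and Proposition 5.2, outside a negligible set we then have
$$\mathcal N_l\le CT^{\varepsilon/10}\mathcal C_{l+1}+\mathrm{polylog}.$$
Corollary 6.4 now gives
$$\mathbb E[\mathcal C_l;G_l]\le T^{-1/30}\big(\mathbb E[\mathcal C_{l+1};G_{l+1}]+1\big).$$
Since $\mathcal C_n\le N$, iteration gives $\mathbb E[\mathcal C_0;G_0]\to0$. So $O_1=\dots=O_k=0$ on any fixed window, with probability tending to 1.

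**Step 2: coupling with Brownian bridges.** Fix $R$. It is likely that a flat interval $[t_1,t_2]$ as in Step 1 contains $[-R-1,R+1]$ and lies in $[-R',R']$, in rescaled time. By Step 1 and (4.4), on this interval
$$|X_k(\tau')-X_k(\tau)-v(\tau'-\tau)|\le\sqrt{|\tau'-\tau|}\ \mathrm{polylog}. \tag{8.2}$$

Put $t=N^{2/3}$ and $\hat f(\tau)=\max_{0\le s\le4t^{1-3\varepsilon}}(f(\tau+s)-vs)$. By (4.5) and Lemma 6.2(a), there is a time $\tau$ within $t^{1-\varepsilon/2}$ after $t_1$ at which $|X_k-\hat f|$ and the gaps among the top $k$ paths exceed $2t^{1/2-\varepsilon}$.

By (8.2) and $X_k>f$, we must have $X_k(\tau)>\hat f(\tau)$. Hence, up to rescaled time $R'$,
$$f(\tau+s)+t^{1/2-\varepsilon}\le X_k(\tau)+(v+t^{2\varepsilon-1/2})s. \tag{8.3}$$
For $s\le4t^{1-3\varepsilon}$ this follows from the definition of $\hat f$. For larger $s$ it follows from (8.2), and beyond $t_2$ from $\sup Y_1\le C$.

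Let $s_1$ be the first time in $[-R',-R]$ at which $Y_k\ge-C-1$, the top $k$ paths are separated as above, and (8.3) holds. Define $s_2$ symmetrically. These times are likely to exist. They form a stopping interval, and its data are likely to be regular.

By Step 1 and Lemma 6.3(a), we can couple $(Y_1,\dots,Y_k)$ on $[s_1,s_2]$, within $o(1)$, to Brownian bridges $\tilde Y_1>\dots>\tilde Y_k$ conditioned to stay above $Y_{k+1}$.

**Step 3: tightness and the Gibbs property.** Condition on $\tilde Y(s)$. By (CH), on $[s,s_2]$ the curve $\tilde Y_i$ dominates its own chord plus the lowest of $i$ ordered Brownian bridges from 0 to 0. The same holds backwards in time.

Taking $s=s_1$ and using $\sup Y_1\le C$, it is likely that $|\tilde Y_i|\le C'$ for all $i$. The forward and backward comparisons then give, inside $[-R+1,R-1]$,
$$\mathbb P\big(|\tilde Y_i(s+h)-\tilde Y_i(s)|>z\sqrt h+2C'h,\ \max_l\sup|\tilde Y_l|\le C'\big)\le Ce^{-z^2/C}.$$
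Chaining proves that $(Y_1,\dots,Y_k)$ is tight.

At a fixed time and for $i<k$, the event that the curves are bounded by $C'$ and $\tilde Y_i-\tilde Y_{i+1}\le z$ has probability $O(z)$. Indeed, lifting the top $i$ curves by tents of heights $2zn$, $n\le1/z$, gives disjoint events of comparable probability.

So limit points are strictly ordered at fixed times. The Brownian resampling kernel is continuous at strictly ordered data. Hence the top $k-1$ limiting curves have the Brownian Gibbs property.

For $k=1$, tightness holds along every sequence of slopes in a compact set. Moving the base point therefore gives
$$\lim_{C\to\infty}\ \sup_s\ \limsup_{N\to\infty}\ \mathbb P\big(|Y_1(s)+s^2/2q|>C\big)=0. \tag{8.4}$$

**Step 4: proof of (H$_{k+1}$).** By (8.4), at the midpoint of $[R,R']$ the curve $Y_1$ is likely to exceed its chord by at least $(R'-R)^2/8q-C$.

Now condition on a floor with $Y_{k+1}<-C''$ on $[R,R']$, and on the tight values of the top $k$ curves at $R$ and $R'$. By Step 2 and (CH), once $C''$ is large, the same excess is likely at most $C_k\sqrt{R'-R}$.

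These bounds are incompatible for large $R'$. So such a floor has arbitrarily small probability. The left side is the same, and the induction is complete.

**Step 5: identifying the limit.** By (8.4) and (AH), every subsequential limit has the form
$$\mathcal Y_j(s)+\zeta,\qquad\mathcal Y_j(s)=\chi\big(\mathcal A_j(s/\beta)-s^2/\beta^2\big),$$
with $\zeta$ independent of $\mathcal A$. The linear term vanishes by (8.4). It remains to show $\zeta=0$.

Assume first that $N^{1/3}|v-v_*|\to\infty$. Choose $\lambda_{1,2}$ with $\Lambda'(\lambda_{1,2})=v\pm N^{-1/3}$, so that $N^{1/3}\vartheta\to2/\sigma^2$. In (3.1), keep only the probes without contacts, and sum over their height at time $\tau_0$. Expanding $F$ to third order gives
$$\limsup_N\ \mathbb E\,e^{-N^{1/3}\vartheta S_N}\le e^{-q/3\sigma^2}.$$
Here $S_N$ is the supremum of $Y_1$ minus the probe, rescaled in the same way and pinned at the origin.

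By (8.1) with $w=\pm2$, this supremum is localized. So Donsker's theorem gives $S_N\Rightarrow S+\zeta$, where
$$S=\sup_s\big(\mathcal Y_1(s)+\sigma B(s)+|s|\big).$$
By (R) with $w_\pm=-\chi/2\sigma^2$, we have $\mathbb Ee^{-2S/\sigma^2}=e^{-q/3\sigma^2}$. Fatou's lemma yields
$$\mathbb E\,e^{-2\zeta/\sigma^2}\le1. \tag{8.5}$$

Next consider $N^{-1/3}\sum_\pm\bar\xi(v\pm N^{-1/3})$. Its mean tends to 0 by Proposition 7.1. Its negative part is uniformly integrable, by Corollary 3.2 and $\bar\xi\ge\xi$. In a Skorokhod representation, its lower limit is at least
$$2\zeta+\sum_\pm\Big(\mathbb E_B\sup_s\big(\mathcal Y_1(s)+\sigma B(s)\mp s\big)-\frac q2\Big).$$
By (R), each term of the sum has mean zero. Fatou's lemma gives $\mathbb E\zeta\le0$. Together with (8.5) and strict convexity of the exponential, this forces $\zeta=0$ almost surely.

Finally, suppose that $N^{1/3}(v-v_*)$ stays bounded along the subsequence. By stationarity of $\mathcal A$, the limit at slope $v+nN^{-1/3}$ has the same shift $\zeta$ for each fixed $n$. This remains true for some $n=n_N\to\infty$ slowly, and the first case then gives $\zeta=0$. ∎
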